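\documentclass[acmsmall,nonacm]{acmart}

\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{mathtools}

\newcommand{\subw}{\mathsf{subw}}
\newcommand{\adw}{\mathsf{adw}}
\newcommand{\entw}{\mathsf{entw}}
\newcommand{\ghw}{\mathsf{ghw}}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\pw}{\mathsf{pw}}
\newcommand{\td}{\mathsf{td}}
\newcommand{\cov}{\mathsf{cov}}
\newcommand{\size}{\mathsf{size}}
\newcommand{\ktree}{\mathrm{tree}}
\newcommand{\kpath}{\mathrm{path}}
\newcommand{\knest}{\mathrm{nest}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}

\title{Entropic Width Is the Monotone Exponent of Conjunctive Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Submodular width bounds the exponent of conjunctive query evaluation from
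above. We determine the exact exponent for monotone computation, without any
complexity assumption. For every fixed union of Boolean conjunctive queries and
\emph{every} database, we show that the smallest monotone circuit for the
lineage is matched, up to a polylogarithmic factor, by splitting the data among
tree decompositions of the query. Recursion and arbitrary monotone real gates do
not help. For a conjunctive query with core $q$, the worst-case size over
databases with $N$ facts is therefore
\[
N^{\entw(q)\pm o(1)},
\]
where $\entw$ is the entropic width. We prove analogous characterisations for
monotone branching programs and formulas. For coloured subgraph isomorphism with
any pattern graph, the three exponents in terms of the number of vertices are
treewidth plus one, pathwidth plus one, and tree-depth. We also obtain an
unconditional form of Marx's submodular width dichotomy for monotone circuits.
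\end{abstract}

\maketitle

\tableofcontents

\clearpage

\section{Introduction}
\label{sec:intro}

\paragraph{Context}
A Boolean conjunctive query (CQ) asks whether a fixed pattern maps
homomorphically into a database. Each such query can be answered in time
polynomial in the number $N$ of facts, and a basic problem of database theory is
to read off the best exponent from the pattern. The leading candidate has been
the \emph{submodular width} ($\subw$) of Marx~\cite{Marx13}. Several algorithms
now run in time $O(N^{\subw+\varepsilon})$ on every
query~\cite{ANS17,jaguar,guanaco}.

Much less is known in the other direction. Marx proved that classes of unbounded
$\subw$ are not fixed-parameter tractable, assuming the Exponential Time
Hypothesis (ETH). Lanzinger~\cite{Lan26} developed a geometric method for
bounding $\subw$ from below and deduced, again under ETH, that polynomial-time
and fixed-parameter tractability coincide on many classes. Among the basic gaps
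he identifies is whether $\subw$ is the optimal exponent. Two developments bear
on this question. Algebraic algorithms beat $\subw$ on some
queries~\cite{AHS25}, so the answer depends on the operations allowed. Moreover,
two refutations of ETH were announced in October 2026 (\cite{Cla26};
see~\cite{Chu26} for an account of both). It is thus important to know which
lower bounds hold unconditionally.

The natural setting is monotone computation. Fix a database $D$. The
\emph{lineage} of a query is the Boolean function that says which subsets of $D$
satisfy it. A correct plan made of joins, semijoins, projections and unions gives
a monotone circuit for the lineage, with one gate for each tuple that it produces
on $D$. A Datalog program gives such a circuit with cycles. The circuit may
depend on $D$ arbitrarily, so statistics, indexes and partitions of the data
come for free.

Tight bounds are known for circuits that must compute more than a truth value.
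Fan, Koutris, and Zhao~\cite{FKZ24} showed that over the tropical semiring the
exponent is the \emph{entropic width} ($\entw$) of Abo Khamis, Ngo, and
Suciu~\cite{ANS17}. Their upper bound holds over every idempotent semiring.
Komarath, Pandey, and Rahul~\cite{KPR22} determined the monotone arithmetic
complexity of homomorphism polynomials, and Berkholz and
Vinall-Smeeth~\cite{BV25} proved lower bounds for factorised representations of
all answers. In these models each derivation spells out one answer. Boolean
circuits have more freedom, since $x\wedge x=x$ and $x\vee(x\wedge y)=x$. A
derivation may read an atom repeatedly and combine pieces of many answers, as
semijoin reduction does.

For monotone Boolean circuits, the exact exponent of cliques is a classical
result of Razborov~\cite{Raz85} and Alon and Boppana~\cite{AB87}. Lifting
theorems~\cite{GGKS18,LMMPZ22} give further lower bounds for functions built
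from product gadgets. For an arbitrary pattern graph $G$ and inputs on $n$
vertices, Kush and Rossman~\cite{KR20} proved the monotone formula bound
$n^{\Omega(\td(G)^{1/3})}$, where $\td$ is tree-depth. To our knowledge, the
exact Boolean exponent of a general query was not known for either circuits or
formulas.

\paragraph{Contribution}
We characterise the monotone complexity of every union of CQs on every single
database. A \emph{cover} is a family of small sets of data values that is rich
enough to supply the bags of a tree decomposition for each minimal match of the
query. Different matches may use different decompositions. The usual dynamic
programme turns a cover into a circuit of proportional size. Our main result is
the converse.

\begin{theorem}[Informal version of Theorems~\ref{thm:main} and~\ref{thm:exponent}]
Fix a union $Q$ of Boolean CQs.
\begin{enumerate}[label=(\roman*)]
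\item On every database, a monotone circuit of size $s$ for the lineage of $Q$
yields a cover of size $s\,(\log s)^{O(1)}$. The circuit may contain cycles.
\item If $Q$ is a single CQ with core $q$, then the worst-case circuit size on
databases with $N$ facts lies between $N^{\entw(q)-o(1)}$ and $O(N^{\entw(q)})$.
\end{enumerate}
\end{theorem}

Thus $\subw$ is the optimal monotone exponent of a core exactly when it equals
$\entw$. Lanzinger, Merkl, and Suciu~\cite{LMS26} recently found a graph on which
the two differ. They are nevertheless bounded on the same classes, and so
bounded $\subw$ is the boundary of fixed-parameter tractability for monotone
circuits.

The proof preserves the shape of the computation. Branching programs correspond
to path decompositions, and formulas to decompositions whose bags grow from the
root to the leaves. For coloured subgraph isomorphism with pattern $G$, the three
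models therefore need sizes
\[
n^{\tw(G)+1},\qquad n^{\pw(G)+1},\qquad n^{\td(G)},
\]
each up to a polylogarithmic factor.

The argument has three steps. First, we find finitely many \emph{templates},
small databases that fail $Q$ and receive every database of small treewidth that
fails $Q$. This is a restricted duality in the sense of Ne\v{s}et\v{r}il and
Ossona de Mendez~\cite{NO06,NO08}. Second, we map the data values randomly into a
template and apply Razborov's approximation method~\cite{Raz85} to the resulting
negative inputs. This gives each gate a \emph{support} of polylogarithmically
many values. Supports are familiar from symmetric circuits~\cite{AD17}, but we
assume no symmetry. Third, we unravel an accepting derivation, as one does for
Datalog~\cite{FV98}, while forgetting each value as soon as it leaves a support.
The unravelled database has small treewidth and maps to no template. It must
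therefore satisfy $Q$, and this produces a decomposition of the query inside the
supports.

Our results do not settle the exponent for unrestricted algorithms. The lower
bounds concern monotone computation. The upper bound, which is essentially that
of~\cite{FKZ24}, is a circuit for a given database, and building this circuit may
take longer than evaluating it.

\paragraph{Organization}
Section~\ref{sec:prelims} fixes notation. Section~\ref{sec:covers} defines covers
and converts them into circuits. Sections~\ref{sec:templates}
and~\ref{sec:supports} construct templates and supports, and
Section~\ref{sec:main} combines them to extract a cover from a monotone
computation. Section~\ref{sec:entropy} determines the worst-case size of covers.
Section~\ref{sec:consequences} collects the consequences for query evaluation,
and Section~\ref{sec:conclusion} discusses open problems.

\section{Preliminaries}
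\label{sec:prelims}

We write $[m]=\{1,\dots,m\}$, and $\log$ has base $2$.

\paragraph{Databases \& Queries}
Fix a finite relational signature in which all arities are positive. A
\emph{database} $D$ is a finite set of facts $R(a_1,\dots,a_r)$, and $\dom(D)$ is
the set of elements occurring in them. A \emph{homomorphism} $f:D\to D'$ is a map
$\dom(D)\to\dom(D')$ that sends facts to facts.

We identify a Boolean CQ $q$ with a nonempty database, whose elements and facts
are called \emph{variables} and \emph{atoms}. A \emph{union of CQs} (UCQ) is a
finite nonempty set $Q$ of CQs. We write $D\models Q$ if some $q\in Q$ has a
homomorphism to $D$. This property is preserved under homomorphisms. A CQ is a
\emph{core} if all its endomorphisms are automorphisms. A UCQ is \emph{reduced}
if its members are cores and none maps to another. Every UCQ is equivalent to a
reduced one.

Throughout, $Q$ is a fixed UCQ, and $k$ bounds both the arities and the number of
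variables of each $q\in Q$. Constants in $O(\cdot)$ and $\Omega(\cdot)$ may
depend on $Q$ and the signature, but never on the database.

\paragraph{Decompositions}
A \emph{tree decomposition} of a database $U$ is a tree $T$ with bags
$B(t)\subseteq\dom(U)$ such that the elements of each fact lie in a common bag,
and the nodes whose bags contain a given element form a subtree. It is a
\emph{path decomposition} if $T$ is a path. It is \emph{nested} if $T$ is rooted
and each bag is contained in the bags of its children. We let $*$ range over the
kinds $\ktree$, $\kpath$ and $\knest$, and speak of $*$-decompositions.

If $f:q\to U$ is a homomorphism and $(T,B)$ is a $*$-decomposition of $U$, then
the bags $f^{-1}(B(t))$ form a $*$-decomposition of $q$. We call it the
\emph{pullback} along $f$.

\paragraph{Widths}
For a CQ $q$ with variable set $V$ and a function $b:2^V\to\mathbb R$, let
\[
\tau^*_b(q):=\min_{(T,B)}\ \max_{t\in V(T)} b(B(t)),
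\]
where the minimum is over $*$-decompositions. For $b(S)=|S|$, the three kinds
give treewidth plus one ($\tw+1$), pathwidth plus one ($\pw+1$), and tree-depth
($\td$).

An \emph{edge} of $q$ is the variable set of an atom. The submodular width
$\subw(q)$ is the supremum of $\tau^{\ktree}_b(q)$ over monotone submodular $b$
with $b(\emptyset)=0$ and $b(e)\le1$ for all edges $e$. Restricting to modular
$b$ gives the adaptive width $\adw(q)$.

For a random vector $\xi=(\xi_v)_{v\in V}$ with finitely many outcomes, let
$h_\xi(S)$ be the Shannon entropy of $(\xi_v)_{v\in S}$. Define
\[
\entw^*(q):=\sup_\xi\frac{\tau^*_{h_\xi}(q)}{\max_e h_\xi(e)},
\]
where $\xi$ ranges over nonconstant vectors and $e$ over edges. The
\emph{entropic width} is $\entw:=\entw^{\ktree}$. By homogeneity and continuity,
this agrees with the definition through edge-dominated limits of entropy
functions~\cite{ANS17}. Entropy is monotone and submodular, and independent
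variables realise every nonnegative modular function. Hence
\begin{equation}
\label{eq:sandwich}
\adw(q)\le\entw(q)\le\subw(q).
\end{equation}

\begin{proposition}[Marx~\cite{Marx13}]
\label{prop:marx}
A class has bounded submodular width if and only if it has bounded adaptive
width.
\end{proposition}

\paragraph{Monotone Programs}
A \emph{monotone program} over $D$ consists of finitely many \emph{gates}, one of
which is the output, and finitely many \emph{rules}. Some gates are
\emph{inputs}, and each input is a fact of $D$. A rule has the form
\[
g\leftarrow g'\qquad\text{or}\qquad g\leftarrow g'\wedge g'',
\]
where $g$ is not an input. On $X\subseteq D$, the \emph{true} gates form the
least set that contains the inputs in $X$ and is closed under the rules. The
program \emph{accepts} $X$ if the output is true. Equivalently, there is a finite
\emph{derivation tree}: its nodes $t$ are labelled by gates $g(t)$, the root by
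the output and the leaves by facts of $X$, and each inner node follows from its
children by a rule.

The \emph{size} of a program is its number of gates plus its number of rules.
Acyclic programs are the same as monotone circuits, up to a constant factor in
size. A program is \emph{linear} if every binary rule has an input among its
premises. Linear programs correspond in the same way to monotone
nondeterministic branching programs. A \emph{monotone formula} is a binary tree
with inner nodes labelled $\wedge$ or $\vee$ and leaves labelled by facts. Its
size is its number of leaves.

Let $D\models Q$. A program or formula \emph{computes the lineage} of $Q$ on $D$
if it accepts exactly the $X\subseteq D$ with $X\models Q$. We write
\[
\size^{\ktree}(Q,D),\qquad \size^{\kpath}(Q,D),\qquad \size^{\knest}(Q,D)
\]
for the least size of a program, a linear program and a formula, respectively,
that computes the lineage. Since the lineage is not constant, we may use the
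constants true and false in constructions and propagate them away afterwards.

\paragraph{Sunflowers}
Distinct sets form a \emph{sunflower} if all their pairwise intersections equal
one set, the \emph{kernel}. Removing the kernel leaves the \emph{petals}.

\begin{proposition}[Erd\H{o}s and Rado~\cite{ER60}]
\label{prop:sunflower}
Let $j\ge1$ and $\ell\ge2$. Every family of more than $j!\,(\ell-1)^j$ sets of
size $j$ contains a sunflower with $\ell$ members.
\end{proposition}

\section{Covers}
\label{sec:covers}

Algorithms that achieve submodular width divide the data into parts and choose a
tree decomposition for each part. Their cost is governed by the number of tuples
placed in bags. The next definition measures the best possible outcome of this
strategy on a given database. It is a variant of the minimum model size of
disjunctive Datalog rules~\cite{ANS17}.

\begin{definition}[Cover]
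\label{def:cover}
Let $D\models Q$, and let $\cC$ be a family of subsets of $\dom(D)$. For a fixed
kind $*$, we say that $\cC$ \emph{serves} $X\subseteq D$ if there are $q\in Q$, a
homomorphism $f:q\to X$ and a $*$-decomposition $(T,B)$ of $q$ such that
\[
f(B(t))\in\cC\qquad\forall t\in V(T).
\]
The family is a \emph{$*$-cover} if it serves every $X\subseteq D$ with
$X\models Q$. The least cardinality of a $*$-cover is $\cov^*(Q,D)$.
\end{definition}

It suffices to serve the images $f(q)$ of homomorphisms $f:q\to D$, because every
$X\models Q$ contains one. Such an image has at most $k$ elements.

\begin{example}
\label{ex:triangle}
Every decomposition of the triangle $R(x,y)\wedge S(y,z)\wedge T(z,x)$ has a bag
containing all three variables. Up to a constant factor, a smallest cover is
therefore as large as the set of triangles in $D$. For the four-cycle on
variables $w,x,y,z$ there is a choice. Each match can be served through the bags
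$wxy$ and $wyz$, or through $wxz$ and $xyz$. A cover makes this choice separately
for each match.
\end{example}

Covers give circuits by the standard construction of factorised
representations~\cite{OZ15,FKZ24}.

\begin{lemma}
\label{lem:upper}
For each kind $*$ we have $\size^*(Q,D)=O(\cov^*(Q,D))$, and the bound is attained
without cycles.
\end{lemma}

\begin{proof}
Let $\cC$ be a $*$-cover. For each $q\in Q$ and each family of variable sets that
is the set of bags of some $*$-decomposition of $q$, fix one such decomposition
$(T,B)$. This list depends only on $Q$. For each entry we build a circuit that
accepts $X$ if and only if some homomorphism $f:q\to X$ maps every bag to a
member of $\cC$. The disjunction of these circuits computes the lineage.

Root $T$, at an end if $*=\kpath$ and at its given root if $*=\knest$. Assign each
atom to one node whose bag contains its variables. Call $f:B(t)\to\dom(D)$
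\emph{admissible} if its image lies in $\cC$ and it sends the atoms assigned to
$t$ to facts of $D$. Each node has at most $k^k|\cC|$ admissible maps. For
admissible $f$, put
\begin{align*}
u(t,f)&:=\bigwedge_{a\text{ assigned to }t}f(a)\ \wedge
\bigwedge_{t'\text{ child of }t}w\bigl(t',f|_{B(t)\cap B(t')}\bigr),\\
w(t',f_0)&:=\bigvee\{u(t',f')\mid f'\text{ is admissible at $t'$ and extends }f_0\}.
\end{align*}
The output is the disjunction of the gates $u(t,f)$ at the root. Maps that agree
along the edges of $T$ combine into one map on the variables, so the circuit is
correct. Each $u$-gate has boundedly many operands and feeds at most one
disjunction. The size is thus $O(|\cC|)$.

If $*=\kpath$, each conjunction has at most one operand that is not an input, so
linear rules suffice. If $*=\knest$, then $B(t)\cap B(t')=B(t)$, so $w(t',f)$
feeds only $u(t,f)$. The circuit is then a formula.
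\end{proof}

Nearly optimal covers can be found greedily.

\begin{lemma}
\label{lem:greedy}
A $*$-cover of size at most $2^k\cov^*(Q,D)$ can be computed in time polynomial
in $|D|$.
\end{lemma}

\begin{proof}
List the homomorphic images of the members of $Q$ in $D$, and start with
$\cC=\emptyset$. While some image $X$ is not served, add all subsets of $\dom(X)$
to $\cC$. A fixed optimal cover serves $X$ using subsets of $\dom(X)$, and at
least one of these was missing from $\cC$. Each round thus adds at most $2^k$
sets, including a new member of the optimal cover.
\end{proof}

\section{Finite Templates}
\label{sec:templates}

Lower bounds for cliques use random colourings with too few colours as negative
inputs. For a general query we need a replacement for the small complete graph
into which these colourings map. It must fail the query, and yet receive the
tree-like databases that fail the query. Its size must be bounded, so that a
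random map into it behaves as prescribed on a few elements with constant
probability.

For graphs, the next lemma is due to Ne\v{s}et\v{r}il and Ossona de
Mendez~\cite{NO06,NO08}. We follow their method and include the proof in the
relational form that we need.

\begin{lemma}
\label{lem:quotient}
There is a constant $m$, depending only on $k$ and the signature, with the
following property. Let $U$ be a database with a tree decomposition whose bags
have at most $k$ elements. Then $U$ maps to a database $W$ with at most $m$
elements such that every CQ with at most $k$ variables that maps to $W$ also maps
to $U$.
\end{lemma}

\begin{proof}
We colour $U$ so that any $k$ colours induce a shallow database, compress each
shallow database, and then combine the compressions.

\smallskip\noindent\emph{Colouring.}
Let $G$ be the graph on $\dom(U)$ in which two elements are adjacent if they
share a bag. Root the decomposition and order the elements by the depth of their
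topmost bag, breaking ties arbitrarily. All earlier neighbours of an element lie
in its topmost bag. Hence there are fewer than $k$ of them, and they are pairwise
adjacent.

Call a path \emph{descending} if each step leads to an earlier element. From any
element, fewer than $k^{k+1}$ others are reached by descending paths with at most
$k$ edges. We can therefore colour greedily with $k^{k+1}$ colours so that the
vertices of each such path have distinct colours.

Let $C$ be a connected vertex set of $G$ that uses at most $k$ colours, and let
$a_0$ be its first element. Consider a shortest path in $G[C]$ from another
element $a$ to $a_0$. No inner vertex of this path is later than both of its
neighbours on the path, since these would be adjacent. As the path ends at the
first element of $C$, it is descending. Any $k+1$ consecutive vertices would have
distinct colours, so the path has fewer than $k$ edges. Thus $a$ and $a_0$ have
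different colours, and deleting $a_0$ removes a colour from $C$.

For a set $I$ of at most $k$ colours, consider the elements with colours in $I$.
Make the first element of each connected component a root, delete it, and
recurse. This gives a rooted forest $F_I$ with at most $k$ levels in which
neighbours in $G$ are ancestor and descendant. Let $U_I$ consist of the facts of
$U$ all of whose elements have colours in $I$. The elements of each such fact lie
on the path from a root of $F_I$ to the deepest of them.

\smallskip\noindent\emph{Compression.}
Let $a_1,\dots,a_d=a$ be the path from a root to $a$ in $F_I$. Define the
\emph{type} of $a$, from the leaves upwards, as the pair consisting of
\[
\{R(i_1,\dots,i_r)\mid i_1,\dots,i_r\in[d],\ R(a_{i_1},\dots,a_{i_r})\in U\}
\]
and the set of types of the children of $a$. Let $\lambda_I(a)$ be the sequence
of types of $a_1,\dots,a_d$. As there are at most $k$ levels, the number of
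possible sequences is bounded in terms of $k$ and the signature.

For each occurring sequence $\sigma$, choose an element $\rho_I(\sigma)$ with
that sequence, in order of increasing length. If $\sigma$ extends a nonempty
sequence $\sigma'$ by one type, choose a child of $\rho_I(\sigma')$. This is
possible because the last type of $\sigma'$ lists the types of the children. Then
$\rho_I\circ\lambda_I$ maps the root path of each element, level by level, to the
root path of an element of the same type. It therefore sends facts of $U_I$ to
facts of $U$.

\smallskip\noindent\emph{Combination.}
Let $\mu(a)$ consist of the colour of $a$ and the sequences $\lambda_I(a)$ for
all $I$ containing that colour. Let $W$ be the image of $U$ under $\mu$. The
number of possible values of $\mu$ is bounded by a constant $m$.

Suppose that $f:q\to W$, where $q$ has at most $k$ variables, and let $I$ be the
set of colours of the values of $f$. The image of an atom under $f$ is the image
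under $\mu$ of a fact of $U$, and this fact lies in $U_I$. Applying $\rho_I$ to
the $I$-component of $f(v)$, for each variable $v$, thus gives a homomorphism
$q\to U$.
\end{proof}

\begin{definition}[Templates]
Let $\cW$ be the finite set of all databases $W$ with $\dom(W)\subseteq[m]$ and
$W\not\models Q$. Its members are the \emph{templates}.
\end{definition}

\begin{corollary}
\label{cor:templates}
Let $U$ have a tree decomposition whose bags have at most $k$ elements. If $U$
maps to no template, then $U\models Q$.
\end{corollary}

\begin{proof}
If $U\not\models Q$, then the database $W$ from Lemma~\ref{lem:quotient} fails
$Q$. After renaming its elements it is a template.
\end{proof}

\section{Supports for Monotone Programs}
\label{sec:supports}

Fix a program of size $s$ that computes the lineage of $Q$ on $D$. Let $\Omega$
be the set of elements occurring in its inputs, so $|\Omega|\le ks$. A template
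$W$ and a map $\varphi:\Omega\to[m]$ define the set
\[
X_{W,\varphi}:=\{R(\bar a)\mid R(\bar a)\text{ is an input and }
R(\varphi(\bar a))\in W\}.
\]
This set maps to $W$. Hence it fails $Q$ and is rejected.

We will describe each gate by partial information about $\varphi$ that almost
certainly makes the gate true. The aim of this section is to show that only a few
elements matter to each description.

\subsection{Closed Families Have Small Supports}

A \emph{term} is a partial map from $\Omega$ to $[m]$ that is defined on at most
$k$ elements. We regard maps as sets of pairs, so $\alpha\subseteq\beta$ means
that $\beta$ extends $\alpha$. There are at most $M:=(1+mks)^k$ terms. Put
\[
p:=\bigl\lceil m^k\ln(2sM^2m^k)\bigr\rceil=O(\log 2s).
\]

\begin{definition}[Closed Families and Supports]
A \emph{flower} with \emph{centre} $\alpha$ consists of $p$ terms
$\alpha_1,\dots,\alpha_p\supsetneq\alpha$ such that the sets
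$\dom(\alpha_i)\setminus\dom(\alpha)$ are pairwise disjoint. A family $A$ of
terms is \emph{closed} if it contains every term that extends one of its members,
and the centre of every flower formed by its members. A set $S\subseteq\Omega$
\emph{supports} $A$ if
\[
\alpha\in A\quad\Longrightarrow\quad\alpha|_S\in A.
\]
\end{definition}

Every superset of a support of a closed family is again a support. The next lemma
gives one small support for an entire chain, however long. We need this strength
for formulas and for real gates.

\begin{lemma}
\label{lem:chain}
Closed families that are totally ordered by inclusion have a common support of
size $O(p^k)$.
\end{lemma}

\begin{proof}
Let $L$ be the set of terms that are minimal in at least one of the families, and
let $S$ be the union of their domains. A term $\alpha$ in one of the families
extends a minimal term of that family, and so does $\alpha|_S$. Hence $S$ is a
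common support, and it remains to bound $|L|$.

The set $L$ contains no flower. Otherwise, choose for each member $\alpha_i$ of
the flower a family in which it is minimal, and let $A$ be the largest of these,
chosen for $\alpha_j$ say. Then $A$ contains the whole flower and thus its
centre. This contradicts the minimality of $\alpha_j$ in $A$.

Suppose that $L$ contains more than $j!\,(kmp)^j$ terms of some size $j\ge1$. By
Proposition~\ref{prop:sunflower}, $kmp$ of them form a sunflower, as sets of
pairs. Its petals are nonempty, and each element of $\Omega$ occurs in at most
$m$ of them. Choosing one petal thus rules out at most $km$ petals whose domains
meet its own. We can greedily choose $p$ petals with disjoint domains, which
gives a flower in $L$. Hence $|L|\le(k+1)!\,(kmp)^k$, and $|S|\le k|L|$.
\end{proof}

We say that a flower \emph{fails} for $\varphi:\Omega\to[m]$ if $\varphi$ extends
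its centre but none of its members.

\begin{lemma}
\label{lem:avoid}
Given at most $sM^2$ flowers and a term $\alpha$, there is a map
$\varphi:\Omega\to[m]$ extending $\alpha$ for which none of these flowers fails.
\end{lemma}

\begin{proof}
Choose $\varphi$ uniformly at random. Given that it extends the centre of a
flower, it extends the $p$ members independently, each with probability at least
$m^{-k}$. The probability that some flower fails is therefore at most
\[
sM^2(1-m^{-k})^p\le sM^2e^{-p/m^k}\le\tfrac12m^{-k}.
\]
On the other hand, $\varphi$ extends $\alpha$ with probability at least $m^{-k}$.
\end{proof}

\subsection{From Gates to Closed Families}

\begin{lemma}
\label{lem:approx}
For every template $W$ there are closed families $A^W_g$, one for each gate $g$,
with the following properties.
\begin{enumerate}[label=(A\arabic*)]
\item If $g$ is the input $R(\bar a)$, then $A^W_g$ contains every term $\alpha$
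that is defined on $\bar a$ and satisfies $R(\alpha(\bar a))\in W$.
\item For a rule $g\leftarrow g'$ we have $A^W_{g'}\subseteq A^W_g$. For a rule
$g\leftarrow g'\wedge g''$ we have $A^W_{g'}\cap A^W_{g''}\subseteq A^W_g$.
\item The family of the output gate is empty.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with empty families. As long as possible, add to some family one missing
term that is required by (A1), by (A2), as an extension of a member, or as the
centre of a flower of members. In the last case, record the flower. The process
stops after at most $sM$ additions, with closed families that satisfy (A1) and
(A2).

Suppose that the family of the output contains a term $\alpha$. By
Lemma~\ref{lem:avoid}, there is a $\varphi\supseteq\alpha$ for which no recorded
flower fails. We show by induction on the order of additions that
\[
\beta\in A^W_g\text{ and }\beta\subseteq\varphi
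\quad\Longrightarrow\quad g\text{ is true on }X_{W,\varphi}.
\]
For an addition by (A1), this is the definition of $X_{W,\varphi}$. For (A2), the
premises of the rule are true by induction. If $\beta$ was added as an extension
of an earlier member, then $\varphi$ extends that member too. If $\beta$ was added
as a centre, then $\varphi$ extends a member of the recorded flower, and this
member was added to $A^W_g$ earlier.

It follows that the program accepts $X_{W,\varphi}$, a contradiction. This proves
(A3).
\end{proof}

We fix these families, and call $S$ a \emph{support of the gate} $g$ if it
supports $A^W_g$ for every template $W$.

\begin{corollary}
\label{cor:supports}
Every gate has a support of size $O(\log^k2s)$. Gates $z_1,\dots,z_n$ have a
common support of this size if the program contains the rules
$z_{i-1}\leftarrow z_i$ for all $1<i\le n$.
\end{corollary}

\begin{proof}
For each template, the families of $z_1,\dots,z_n$ form a chain by (A2). Apply
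Lemma~\ref{lem:chain} and take the union over the constantly many templates. The
first statement is the case $n=1$.
\end{proof}

\section{From Programs to Covers}
\label{sec:main}

We keep the notation of Section~\ref{sec:supports}. Supports were constructed
from inputs that the program rejects. We now show that they also control the
inputs it accepts. A derivation still contains a match of the query if each gate
forgets all elements outside its support.

\subsection{Unravelling a Derivation}

Choose a support $S_g$ for each gate $g$. Let $X$ be an accepted set of inputs
with $|\dom(X)|\le k$, and let $T$ be a derivation tree for $X$.

\begin{definition}[Unravelling]
\label{def:unravel}
An element $a\in\dom(X)$ \emph{passes} the edge of $T$ between a node $t$ and its
parent if $a\in S_{g(t)}$. For a node $t$, let $a^t$ be the pair $(a,C)$, where
$C$ is the set of nodes reachable from $t$ along edges that $a$ passes. The
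\emph{unravelling} of $T$ is the database
\[
U:=\{R(a_1^\ell,\dots,a_r^\ell)\mid
\ell\text{ is a leaf of $T$ labelled by }R(a_1,\dots,a_r)\in X\}.
\]
We write $\pi:U\to X$ for the homomorphism $(a,C)\mapsto a$.
\end{definition}

For $u=(a,C)\in\dom(U)$, let $T_u$ be the smallest subtree of $T$ that contains
all leaves whose fact in $U$ contains $u$. It lies inside $C$, so
\begin{equation}
\label{eq:passes}
\pi(u)\text{ passes every edge of }T_u.
\end{equation}
The bags $B(t):=\{u\mid t\in V(T_u)\}$ form a tree decomposition of $U$. Each
element of $B(t)$ has the form $a^t$ with $a\in\dom(X)$, so $|B(t)|\le k$.

\begin{lemma}
\label{lem:unravel}
The unravelling $U$ satisfies $Q$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:templates}, it suffices to rule out a homomorphism
$\psi:U\to W$ to a template. Suppose that one exists. Extend it arbitrarily, with
values in $[m]$, to the pairs $a^t$ that do not occur in $U$. For each node $t$
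define the term
\[
\alpha_t:\dom(X)\to[m],\qquad \alpha_t(a):=\psi(a^t).
\]
We show from the leaves upwards that $\alpha_t\in A^W_{g(t)}$. At a leaf this
follows from (A1), since $\psi$ maps the fact of that leaf into $W$.

Let $t'$ be a child of $t$, and write $S=S_{g(t')}$. For $a\in S\cap\dom(X)$ we
have $a^{t'}=a^t$, so $\alpha_t$ extends $\alpha_{t'}|_S$. By induction and the
definition of a support, $\alpha_{t'}|_S\in A^W_{g(t')}$. This family is closed,
so it contains $\alpha_t$. As this holds for every child of $t$, (A2) gives
$\alpha_t\in A^W_{g(t)}$.

At the root we obtain a contradiction to (A3).
\end{proof}

\begin{corollary}
\label{cor:serve}
Let $(T',B')$ be any $*$-decomposition of $U$. Suppose that, for every node $t$,
the family $\cC$ contains all subsets of $\pi(B'(t))$ with at most $k$ elements.
Then $\cC$ serves $X$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:unravel} there are $q\in Q$ and $f:q\to U$. Pull $(T',B')$ back
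along $f$. The homomorphism $\pi\circ f:q\to X$ maps the bag $f^{-1}(B'(t))$ to a
subset of $\pi(B'(t))$ with at most $k$ elements.
\end{proof}

It is enough to serve the sets $X$ considered here. Indeed, each homomorphic
image of a member of $Q$ has at most $k$ elements and is accepted, and it remains
accepted when the facts that are not inputs are removed.

\subsection{Programs and Linear Programs}

\begin{lemma}
\label{lem:programs}
If a program of size $s$ computes the lineage of $Q$ on $D$, then
$\cov^{\ktree}(Q,D)=O(s\log^{k^2}2s)$. If the program is linear, the same bound
holds for $\cov^{\kpath}(Q,D)$.
\end{lemma}

\begin{proof}
Choose supports $S_g$ of size $O(\log^k2s)$ by Corollary~\ref{cor:supports}.
Enlarge the support of each input to include the elements of that fact. Consider
the following sets: the support of each input, and for each rule the union of the
supports of its premises. There are at most $s$ of them. Let $\cC$ consist of all
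their subsets with at most $k$ elements. Then $|\cC|=O(s\log^{k^2}2s)$, and $\cC$
does not depend on $X$.

Consider the decomposition $(T,B)$ of an unravelling. At a leaf $\ell$, the set
$\pi(B(\ell))$ consists of the elements of its fact and lies in $S_{g(\ell)}$.
Now let $t$ be an inner node and $u\in B(t)$. Then $t$ lies on a path in $T_u$
between two leaves of $T$, so $T_u$ contains the edge from $t$ to some child
$t'$. By \eqref{eq:passes}, $\pi(u)\in S_{g(t')}$. Thus $\pi(B(t))$ lies in the
set associated with the rule used at $t$. Corollary~\ref{cor:serve} shows that
$\cC$ is a tree-cover.

If the program is linear, the inner nodes of $T$ form a path. Merge the bag of
each leaf into that of its parent, unless $T$ is a single node. This gives a path
decomposition of $U$. The image of each new bag under $\pi$ still lies in the set
associated with the rule, so $\cC$ is a path-cover.
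\end{proof}

\subsection{Formulas}

To obtain a nested decomposition, we must keep an element in all bags below the
node where it is introduced. A deep formula could accumulate too many supports in
this way. We avoid this by cutting the formula into heavy paths and using one
support for all conjunctions on a path.

\begin{lemma}
\label{lem:formulas}
If a monotone formula of size $s$ computes the lineage of $Q$ on $D$, then
$\cov^{\knest}(Q,D)=O(s\log^{k^2+k}2s)$.
\end{lemma}

\begin{proof}
At each inner node of the formula, call a child with the larger number of leaves
\emph{heavy} and the other child \emph{light}, breaking ties arbitrarily. The
edges to heavy children split the formula into $s$ paths, each ending at a leaf.
A light child has at most half the leaves of its parent. Hence the route from the
root to any node meets at most $1+\log s$ of these paths.

\smallskip\noindent\emph{An equivalent program.}
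Let $\gamma=(v_1,\dots,v_{r+1})$ be one of the paths, from top to bottom. For
$i\le r$ let $c_i$ be the light child of $v_i$, and let $c_{r+1}$ be the fact at
the leaf $v_{r+1}$. Let $j_1<\dots<j_n$ be the positions of the $\wedge$-nodes,
and let $n(i)$ be the number of these positions that are smaller than $i$. By
distributivity, the value at $v_1$ is
\[
\bigvee_{i\in[r+1]\setminus\{j_1,\dots,j_n\}}
\bigl(c_{j_1}\wedge\dots\wedge c_{j_{n(i)}}\wedge c_i\bigr).
\]
Introduce gates $g_\gamma,z_1,\dots,z_n$ and the rules
\begin{align*}
z_1&\leftarrow c_{j_1},\qquad z_i\leftarrow z_{i-1}\wedge c_{j_i}
&&(1<i\le n),\\
g_\gamma&\leftarrow z_{n(i)}\wedge c_i
&&(i\in[r+1]\setminus\{j_1,\dots,j_n\}).
\end{align*}
The premise $z_0$ is omitted, and there are no $z$-gates if $n=0$. For $i\le r$,
the symbol $c_i$ here denotes the gate $g_{\gamma'}$ of the path $\gamma'$ that
starts at $c_i$. The output is the gate of the path that starts at the root.
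Together, these rules form a program of size $O(s)$ for the lineage.

Add the rules $z_{i-1}\leftarrow z_i$ for each path. They do not change which
gates are true. By Corollary~\ref{cor:supports}, the $z$-gates of $\gamma$ now
have a common support $\Sigma_\gamma$ of size $O(\log^k2s)$. Use it for all of
them, and use arbitrary supports for the other gates.

\smallskip\noindent\emph{The cover.}
Let $K_\gamma$ contain the elements of the fact at the end of $\gamma$, together
with $\Sigma_{\gamma'}$ for every path $\gamma'$ met on the route from the root
to $\gamma$, including $\gamma$ itself. Then $|K_\gamma|=O(\log^{k+1}2s)$. Let
$\cC$ consist of all subsets with at most $k$ elements of the sets $K_\gamma$.
It has the claimed size.

Take a derivation tree $T$ for $X$ that does not use the added rules, and let $U$
be its unravelling. Each inner node of $T$ \emph{belongs} to the path for which
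its gate was introduced, and each leaf belongs to the same path as its parent.
If $t$ belongs to $\gamma$, then its ancestors belong to $\gamma$ or to paths on
the route to $\gamma$.

For $u\in\dom(U)$, let $t_u$ be the topmost node of $T_u$, and let it belong to
$\gamma$. If $t_u$ is a leaf, then $\pi(u)$ occurs in the fact at the end of
$\gamma$. Otherwise $t_u$ has two children, and $T_u$ contains the edges to both.
Every binary rule has a $z$-gate of its own path as a premise, so
\eqref{eq:passes} gives $\pi(u)\in\Sigma_\gamma$.

Finally, put
\[
B'(t):=\{u\in\dom(U)\mid t_u\text{ is $t$ or an ancestor of }t\}.
\]
These bags contain the bags $B(t)$, they grow from parent to child, and each
element occupies a subtree. So $(T,B')$ is a nested decomposition of $U$. By the
previous two paragraphs, $\pi(B'(t))\subseteq K_\gamma$ whenever $t$ belongs to
$\gamma$. Corollary~\ref{cor:serve} completes the proof.
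\end{proof}

Lemmas~\ref{lem:upper}, \ref{lem:programs} and~\ref{lem:formulas} together give
our main theorem.

\begin{theorem}
\label{thm:main}
For every UCQ $Q$ there is a constant $c$ such that, for every database
$D\models Q$ and each kind $*\in\{\ktree,\kpath,\knest\}$,
\[
\frac{\cov^*(Q,D)}{c\,\log^{k^2+k}\bigl(2\cov^*(Q,D)\bigr)}
\ \le\ \size^*(Q,D)\ \le\ c\,\cov^*(Q,D).
\]
\end{theorem}

\begin{proof}
The upper bound is Lemma~\ref{lem:upper}. For $s=\size^*(Q,D)$,
Lemmas~\ref{lem:programs} and~\ref{lem:formulas} give
$\cov^*(Q,D)=O(s\log^{k^2+k}2s)$. The upper bound allows us to replace $s$ by
$\cov^*(Q,D)$ inside the logarithm.
\end{proof}

In the setting of Example~\ref{ex:triangle}, for instance, monotone triangle
detection on the subsets of any database costs about as much as listing its
triangles.

\subsection{Monotone Real Gates}

The lower bound also holds when gates compute with numbers. In a \emph{monotone
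real circuit}~\cite{Pud97}, an input has value $1$ if its fact is present and $0$
otherwise. Every other gate $g$ applies an arbitrary nondecreasing function
$F_g:\mathbb R^2\to\mathbb R$ to two earlier gates. We write $g(X)$ for the value
on $X$, and the circuit accepts if the output has value at least $1$. This
includes sums and products of nonnegative counts, minima, maxima and thresholds.

\begin{proposition}
\label{prop:real}
If a monotone real circuit with $s$ gates computes the lineage of $Q$ on $D$,
then $\cov^{\ktree}(Q,D)=O(s\log^{k^2}2s)$.
\end{proposition}

\begin{proof}
Define $\Omega$, terms and flowers as in Section~\ref{sec:supports}, and fix a
template $W$. We define functions $b_g\le\hat b_g$ on terms, gate by gate. For an
input, $b_g(\alpha)=1$ if $\alpha$ is defined on its fact and maps it into $W$,
and $b_g(\alpha)=0$ otherwise. For a gate with operands $g',g''$, put
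\[
b_g(\alpha):=F_g\bigl(\hat b_{g'}(\alpha),\hat b_{g''}(\alpha)\bigr).
\]
For each of the at most $M$ values $\theta$ of $b_g$, let $A_{g,\theta}$ be the
least closed family containing $\{\alpha\mid b_g(\alpha)\ge\theta\}$. Construct it
by adding one term at a time, and record the at most $M$ flowers used. Let
$\hat b_g(\alpha)$ be the largest $\theta$ with $\alpha\in A_{g,\theta}$.

For each $g$, these families form a chain. Lemma~\ref{lem:chain} thus gives a set
$S_g$ of size $O(\log^k2s)$ such that $\hat b_g(\alpha)$ depends only on
$\alpha|_{S_g}$. By taking unions, we use the same $S_g$ for all templates.

Suppose that no recorded flower fails for $\varphi$. We claim that
$g(X_{W,\varphi})\ge\hat b_g(\alpha)$ for all terms $\alpha\subseteq\varphi$.
Proceed by induction on $g$. With $b_g$ in place of $\hat b_g$, the inequality is
immediate for inputs, and for other gates it follows from the monotonicity of
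$F_g$. As in Lemma~\ref{lem:approx}, if $\varphi$ extends a member of
$A_{g,\theta}$, then it extends a term $\beta$ with $b_g(\beta)\ge\theta$. This
proves the claim. At most $sM^2$ flowers were recorded and every $X_{W,\varphi}$
is rejected, so Lemma~\ref{lem:avoid} gives $\hat b_g(\alpha)<1$ for the output
$g$ and every term $\alpha$.

Now let $X$ be an accepted set of inputs with at most $k$ elements. Unfold the
whole circuit into a tree $T$ and form $U$ as in Definition~\ref{def:unravel}.
Leaves whose fact is not in $X$ contribute nothing to $U$. If $\psi:U\to W$,
define $\alpha_t$ as in Lemma~\ref{lem:unravel}. Then $\hat b_{g(t)}(\alpha_t)$ is
at least the value of $g(t)$ on $X$. This is clear at the leaves. It passes to an
inner node $t$ because $\alpha_t$ agrees with $\alpha_{t'}$ on $S_{g(t')}$ for
both children $t'$, and $F_{g(t)}$ is nondecreasing. At the root it contradicts
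the previous paragraph. Hence $U$ maps to no template and $U\models Q$. The
construction of the cover in Lemma~\ref{lem:programs} now applies, with gates in
place of rules.
\end{proof}

\section{Connecting Covers and Entropic Width}
\label{sec:entropy}

Theorem~\ref{thm:main} reduces worst-case monotone complexity to the question of
how large a smallest cover can be. The answer is essentially contained in the
work on disjunctive Datalog rules and semiring circuits~\cite{ANS17,FKZ24}. We
give short proofs for all three kinds, allowing self-joins and unions.

\begin{lemma}
\label{lem:entropy-upper}
Let $w=\max_{q\in Q}\entw^*(q)$. If $D\models Q$ and $|D|\le N$, then
$\cov^*(Q,D)=O(N^w)$.
\end{lemma}

\begin{proof}
We treat each $q\in Q$ separately and take the union of the resulting families.
Call a family $\cB$ of variable sets \emph{blocking} if it contains a bag of every
$*$-decomposition of $q$. For each blocking $\cB$, choose a maximal set $Y_\cB$ of
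homomorphisms $q\to D$ any two of which differ on every $B\in\cB$.

If $|Y_\cB|\ge2$, let $\xi$ be uniform on $Y_\cB$. Then $h_\xi(B)=\log|Y_\cB|$ for
all $B\in\cB$, while $h_\xi(e)\le\log N$ for all edges $e$. Therefore
\[
\log|Y_\cB|\le\tau^*_{h_\xi}(q)\le w\log N.
\]
So $|Y_\cB|\le N^w$ in all cases. Let $\cC$ consist of the sets $y(B)$ with $\cB$
blocking, $y\in Y_\cB$ and $B\in\cB$. Then $|\cC|=O(N^w)$.

Let $f:q\to D$, and put $\cB:=\{B\mid f(B)\notin\cC\}$. If $\cB$ were blocking,
then by maximality $f$ would agree with some $y\in Y_\cB$ on some $B\in\cB$. This
would give $f(B)\in\cC$, a contradiction. Hence some $*$-decomposition has no bag
in $\cB$, and $\cC$ serves $f(q)$.
\end{proof}

The converse uses the type-class construction of Chan and Yeung~\cite{CY02}.

\begin{lemma}
\label{lem:entropy-lower}
Let $Q$ be reduced, $q\in Q$ and $\varepsilon>0$. For all large $N$ there is a
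database $D\models Q$ with $|D|\le N$ and
$\cov^*(Q,D)\ge N^{\entw^*(q)-\varepsilon}$.
\end{lemma}

\begin{proof}
Choose $\xi$ such that $a:=\max_eh_\xi(e)$ and $b:=\tau^*_{h_\xi}(q)$ satisfy
$b/a>\entw^*(q)-\varepsilon$. By continuity we may assume that its $d$ outcomes
have rational probabilities. Let $n$ be a multiple of their common denominator.
Let $Y$ be the set of sequences of $n$ outcomes in which each outcome occurs with
frequency exactly equal to its probability. For $y\in Y$ and a variable $v$, let
$y_v$ be the sequence of $v$-coordinates. Put
\[
f_y(v):=(v,y_v),\qquad D:=\bigcup_{y\in Y}f_y(q).
\]

Permuting the $n$ positions acts transitively on $Y$. For a variable set $B$, the
restrictions $f_y|_B$ therefore correspond to all sequences with the marginal
frequencies of $\xi$ on $B$, and each arises from equally many $y$. By the
standard estimate for multinomial coefficients~\cite[Theorem~11.1.3]{CT06}, their
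number lies between
\[
(n+1)^{-d}\,2^{nh_\xi(B)}\qquad\text{and}\qquad 2^{nh_\xi(B)}.
\]
In particular, $|D|\le|q|\,2^{na}$.

Let $\cC$ be a $*$-cover and $y\in Y$. The database $f_y(q)$ is isomorphic to
$q$. As $Q$ is reduced, the only homomorphisms from members of $Q$ into it are
the maps $f_y\circ\sigma$ with $\sigma$ an automorphism of $q$. Automorphisms
take $*$-decompositions to $*$-decompositions. Hence $\cC$ contains $f_y(B)$ for
all bags $B$ of some $*$-decomposition of $q$, and one of these bags has
$h_\xi(B)\ge b$.

The set $f_y(B)$ determines both $B$ and $f_y|_B$. It can thus play this role for
at most a fraction $(n+1)^d2^{-nb}$ of all $y\in Y$, and
\[
|\cC|\ge(n+1)^{-d}\,2^{nb}.
\]
Take the largest permitted $n$ with $|q|\,2^{na}\le N$. Up to a factor depending
only on $q$ and $\xi$, the bound is $N^{b/a}/\log^dN$, which proves the claim.
\end{proof}

\begin{theorem}
\label{thm:exponent}
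Let $Q$ be a reduced UCQ, let $*$ be a kind, and let $w=\max_{q\in Q}\entw^*(q)$.
Then
\[
N^{w-o(1)}\ \le\ \max_{\substack{D\models Q\\ |D|\le N}}\size^*(Q,D)\ \le\ O(N^w).
\]
For $*=\ktree$, the same bounds hold for monotone circuits and for monotone real
circuits.
\end{theorem}

\begin{proof}
Combine Lemmas~\ref{lem:entropy-upper} and~\ref{lem:entropy-lower} with
Theorem~\ref{thm:main} and Proposition~\ref{prop:real}. The construction in
Lemma~\ref{lem:upper} is a monotone circuit, and hence also a monotone real
circuit.
\end{proof}

\section{Complexity Consequences}
\label{sec:consequences}

We first return to the question of the optimal exponent. By
Theorem~\ref{thm:exponent} and \eqref{eq:sandwich}, submodular width is the
monotone exponent of a core $q$ if and only if $\entw(q)=\subw(q)$. In particular,
each modular or entropic witness for large submodular width is now an
unconditional lower bound with the same exponent. On the $32$-vertex graph of
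Lanzinger, Merkl, and Suciu~\cite{LMS26}, with one relation for each edge, the
monotone exponent is strictly smaller than the submodular width.

For classes of queries, the distinction disappears. The next theorem is the
monotone counterpart of the dichotomies of Marx~\cite{Marx13} and
Lanzinger~\cite{Lan26}. It needs neither ETH nor recursive enumerability. Its
last part refers to the gauge-routing ratio of~\cite[Section~6]{Lan26}. We use
only the structural fact proved there: on a class where this ratio is bounded,
$\subw$ is bounded if and only if the generalised hypertree width $\ghw$ is
bounded.

\begin{theorem}
\label{thm:dichotomy}
Let $\cQ$ be any class of Boolean CQs, over possibly different signatures. The
following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item The cores of $\cQ$ have bounded submodular width.
\item The cores of $\cQ$ have bounded entropic width.
\item There are a function $f$ and a constant $c$ such that the lineage of each
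$q\in\cQ$ on each $D\models q$ has a monotone circuit of size at most
$f(q)|D|^c$.
\end{enumerate}
If the hypergraphs of the cores have bounded gauge-routing ratio, these are also
equivalent to:
\begin{enumerate}[label=(\roman*),resume]
\item The cores of $\cQ$ have bounded generalised hypertree width.
\item The lineages have monotone circuits of size polynomial in the lengths of
$q$ and $D$.
\end{enumerate}
\end{theorem}

\begin{proof}
Statements (i) and (ii) are equivalent by \eqref{eq:sandwich} and
Proposition~\ref{prop:marx}. A query has the same lineage as its core, so (ii)
and (iii) are equivalent by Theorem~\ref{thm:exponent}.

Under the additional assumption, (i) and (iv) are equivalent by~\cite{Lan26}.
Clearly (v) implies (iii). Finally, a core with $\ghw\le w$ has a tree
decomposition with at most one node per variable in which each bag is covered by
$w$ edges. At most $|D|^w$ maps on a bag are consistent with its covering atoms.
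Using only these maps in the construction of Lemma~\ref{lem:upper} gives a
circuit of polynomial size. Thus (iv) implies (v).
\end{proof}

Next we measure inputs by their number of elements. For a graph $G$ without
isolated vertices, \emph{coloured subgraph isomorphism} has a class of $n$
vertices for each vertex of $G$. It has one input for each pair of vertices from
adjacent classes. It asks for a copy of $G$ that takes each vertex from its own
class.

\begin{corollary}
\label{cor:graphs}
Up to a factor $(\log n)^{O(1)}$, coloured subgraph isomorphism for a fixed graph
$G$ has monotone circuit size $n^{\tw(G)+1}$, monotone nondeterministic branching
program size $n^{\pw(G)+1}$, and monotone formula size $n^{\td(G)}$.
\end{corollary}

\begin{proof}
The problem is the lineage of the CQ $q$ with one relation for each edge of $G$,
on the database of all possible input pairs. Let $t$ be the least possible
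maximum bag size in a $*$-decomposition of $q$. The sets with at most $t$
elements form a $*$-cover of size $O(n^t)$. Conversely, a $*$-cover contains, for
each copy of $G$, a set consisting of at least $t$ of its vertices. Such a set
lies in at most a fraction $n^{-t}$ of the copies. Hence the smallest cover has
size $\Theta(n^t)$, and Theorem~\ref{thm:main} applies.
\end{proof}

Since Theorem~\ref{thm:main} holds on each database and allows cycles, it also
limits every rewriting of a query into Datalog. The translation is the standard
one~\cite{ACY95}.

\begin{corollary}
\label{cor:datalog}
Let $\Pi$ be a Datalog program without negation whose goal is equivalent to $Q$.
It may use arbitrary fixed built-in relations, such as order and arithmetic. Let
$D\models Q$, and suppose that $s$ ground rule instances have true bodies in the
least fixpoint of $\Pi$ on $D$. Then
$\cov^{\ktree}(Q,D)=O(s\log^{k^2}2s)$, with a constant that may depend on $\Pi$.
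\end{corollary}

\begin{proof}
Every rule instance used on a subset of $D$ is among these $s$ instances. Delete
their built-in atoms and split long bodies into binary rules. This gives a
monotone program of size $O(s)$ for the lineage, to which
Lemma~\ref{lem:programs} applies.
\end{proof}

Finally, the lower bound certifies that a simple compilation procedure is nearly
optimal.

\begin{corollary}
\label{cor:compile}
For a fixed UCQ $Q$, given $D\models Q$, one can construct in polynomial time a
monotone circuit, a linear program and a monotone formula for the lineage, each
within a factor $(\log 2|D|)^{O(1)}$ of the minimum size in its model.
\end{corollary}

\begin{proof}
Apply the construction of Lemma~\ref{lem:upper} to the cover from
Lemma~\ref{lem:greedy}. Theorem~\ref{thm:main} bounds the ratio, since a smallest
cover has size $O(|D|^k)$.
\end{proof}

\section{Conclusion \& Outlook}
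\label{sec:conclusion}

\subsection{Conclusion}
Dividing the data among tree decompositions is an optimal monotone strategy for a
fixed union of conjunctive queries, on every database and up to a polylogarithmic
factor. The exponent of this strategy is the entropic width, and it is bounded on
a class of cores exactly when the submodular width is bounded. Restricting the
computation to branching programs or formulas restricts the decompositions to
paths or nested bags.

\subsection{Directions for Future Research}

\paragraph{Uniform Algorithms}
Lemma~\ref{lem:greedy} lists all matches before it builds a cover. An algorithm
that finds a cover of size $N^{\entw(q)+o(1)}$ within the same time bound would
evaluate $q$ with the optimal monotone exponent. We do not know whether one
exists for every query.

\paragraph{Computing the Exponent}
Submodular width is the value of finitely many linear programs, whereas entropic
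width involves all information inequalities. The branchwidth description
in~\cite{Lan26} applies to each entropic witness separately. It may therefore
help to estimate the monotone exponent through cuts, even where exact computation
is out of reach.

\paragraph{Dependence on the Query}
The templates of Section~\ref{sec:templates} are very large as a function of $k$,
and we did not optimise the power of the logarithm. Smaller templates for
particular classes would extend the lower bounds to queries that grow
substantially with the database.

\end{document}
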